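# Rectifiability of the boundary of a varifold and contact surfaces of Cheeger sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for the first variation of an arbitrary $k$-varifold in $\mathbb R^d$, assuming only that it is a Radon measure. This measure vanishes on $\mathcal H^{k-1}$-null sets, its $(k-1)$-dimensional part is rectifiable, and it is a countable sum of measures of finite Jones–Wolff energy. Consequently, closed purely unrectifiable sets of finite $\mathcal H^{k-1}$ measure are removable for minimal surfaces with bounded area ratios, in every codimension. For a Cheeger set of any bounded open subset of $\mathbb R^d$, $d\ge3$, the contact surface either has infinite $\mathcal H^{d-2}$ measure or contains a rectifiable set of positive measure.

## 1. Introduction

A Cheeger set of a bounded open set $\Omega\subset\mathbb R^d$ minimizes $P(E)/\mathcal L^d(E)$ among the subsets $E$ of $\Omega$. Inside $\Omega$ its boundary has constant mean curvature, equal to the minimum value $h(\Omega)$. The force that holds $E$ in place therefore acts only on the *contact surface* $\Gamma=\partial E\cap\partial\Omega$.

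Caroccia and Ciani [7] asked how small $\Gamma$ can be. They proved that $\mathcal H^{d-2+\alpha}(\Gamma)>0$ if $\partial\Omega\in C^{1,\alpha}$, and that $\mathcal H^{d-2}(\Gamma)=\infty$ if $\partial\Omega\in C^1$, by showing that smaller sets are removable for the mean curvature equation. Below $C^1$ regularity, sets of finite $\mathcal H^{d-2}$ measure need not be removable, as the rim of a lens shows. One would like to know which of them can hold a surface in place, and in particular whether a Cantor set can.

This is a question about varifolds. The first variation $\delta V$ of a smooth $k$-dimensional surface consists of its mean curvature and of a measure on its $(k-1)$-dimensional boundary. We show that a rectifiable boundary exists whenever $\delta V$ is a measure. The complete statements are in Section 3.

**Theorem.** *Let $2\le k\le d$, and let $V$ be any $k$-varifold of locally bounded first variation in an open subset of $\mathbb R^d$. Then*
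$$\delta V=g\,\mathcal H^{k-1}\llcorner J+\delta_0V,$$
*where $J$ is $(k-1)$-rectifiable, $g$ is normal to $J$, and $\delta_0V$ vanishes on every set of $\sigma$-finite $\mathcal H^{k-1}$ measure.*

*In particular, for $d\ge3$ the contact surface of a Cheeger set is never a purely unrectifiable set of finite $\mathcal H^{d-2}$ measure.*

For $k=d$ a varifold is a measure $u\mathcal L^d$ with $\delta V=-Du$, and this is the theorem of De Giorgi, Federer and Vol'pert [3]. For currents there is the boundary rectifiability theorem of Federer and Fleming [12]. Its proof uses projections, which commute with the boundary operator but not with the first variation.

For varifolds, the earlier results known to us need additional structure. Allard [2] prescribes a smooth boundary, and Mantegazza [16] treats integral varifolds with a generalized second fundamental form. The closest result is due to De Masi [10]. He considers rectifiable varifolds with density at least one and mean curvature in $L^p$, $p>1$, which meet a $C^2$ hypersurface orthogonally. He proves that their boundary measure is rectifiable where it has positive lower and finite upper $(k-1)$-density. None of these hypotheses is needed here. The theory of measures under differential constraints [4] describes the weight $\|V\|$ rather than $\delta V$.

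The removability of purely unrectifiable sets is the analogue, for minimal surfaces, of the theorem of David and Mattila [9] and of Nazarov, Tolsa and Volberg [18] on Lipschitz harmonic functions. In that linear problem, general removable sets are characterized by the Jones–Wolff energy [8]. A recent preprint [20] derives rectifiability from bounds on the Riesz transform in higher codimension, for Ahlfors regular measures. Our measures need not be Ahlfors regular, and no bound on their Riesz transform is given.

### 1.1. Structure of the proof

Write $\delta V=\eta\mu$ with $|\eta|=1$. The monotonicity formula bounds the density of $V$ at $x$, and the deviation of $V$ from a cone with vertex $x$, by
$$\int\frac{(y-x)\cdot\eta(y)}{|y-x|^k}\,d\mu(y).$$
This integral need not converge absolutely. Its kernel is odd, however, so its average with respect to $\mu$ would vanish if $\eta$ were constant.

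We stop at the scale where the density of $V$ reaches a large value $\Lambda$. Let $\mathcal D$ be the averaged deviation from cones, and $\mathcal W$ the Jones–Wolff energy of $\mu$, down to that scale. Since $\eta$ is $\varepsilon$-close in $L^2(\mu)$ to a Lipschitz field, the cancellation and an estimate of Girela-Sarrión [13] give
$$\mathcal D\lesssim\varepsilon\,(\Lambda+\mathcal W^{1/2}).$$
The main step is the opposite inequality
$$\mathcal W\lesssim\Lambda^2+\Lambda\mathcal D.$$
Together they bound both quantities and show that stopping is rare.

Bounding flatness by the defect in a monotonicity formula is an idea of Naber and Valtorta [17]. It is not enough here, because a half-plane is a cone about each of its points. We show instead that $\mu$ is almost invariant under $k-1$ independent translations, and we convert this invariance into flatness by a heat flow inequality.

### 1.2. Open problems

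We do not know whether the bound on area ratios in Corollary 3.3 can be dropped, or whether the tangent varifolds in Theorem 3.2 are unique. We also do not know whether Theorem 3.4(b) holds for every bounded open set.

### 1.3. Plan of the paper

Section 2 fixes the notation and quotes the tools we use. Section 3 states the results. Section 4 contains the two estimates on approximate invariance. The energy bound is proved in Section 5 and its consequences in Section 6. A square function estimate is left to the Appendix.

## 2. Notation and preliminaries

### 2.1. General notation

Throughout, $2\le k\le d$ and $n=k-1$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $d$. A set is *$n$-rectifiable* if countably many $C^1$ submanifolds of dimension $n$ cover $\mathcal H^n$-almost all of it.

Balls are open. A ball called $B$ has centre $c$ and radius $r$, and $tB=B_{tr}(c)$. We put $\phi_B(y)=\phi((y-c)/r)$, and we integrate over families of balls with the measure $dB=r^{-d-1}dc\,dr$. The letter $R$ ranges over $1,2,4,\dots$ Finally,
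$$K=3d+3,\qquad N=3K,\qquad w(z)=(1+|z|)^{1-N},\qquad\gamma(z)=e^{-|z|^2/2}.$$

### 2.2. Varifolds

A $k$-varifold in an open set $U$ is a Radon measure $V$ on the pairs $(y,S)$, where $y\in U$ and $S$ is a $k$-dimensional subspace. Its projection on $U$ is $\|V\|$, and $S^\perp$ denotes the projection on the orthogonal complement of $S$. The first variation is *locally bounded* if
$$\delta V(X):=\int\operatorname{div}_SX\,dV=\int X\cdot\eta\,d\mu\qquad\text{for all }X\in C^1_c(U;\mathbb R^d),$$
where $\mu=\|\delta V\|$ is a Radon measure and $|\eta|=1$. The monotonicity formula [1, 5.1] then gives, for $r<s$,
$$r^{-k}\|V\|(B_r(c))\le s^{-k}\|V\|(B_s(c))+\int_r^st^{-k}\mu(B_t(c))\,dt.\tag{2.1}$$

### 2.3. The Jones–Wolff energy

For a finite measure $\nu$ set
$$\theta_\nu(x,r)=\frac{\nu(B_r(x))}{r^n},\qquad\beta_\nu(x,r)^2=\inf_L\frac1{r^{n+2}}\int_{B_r(x)}\operatorname{dist}(y,L)^2\,d\nu(y),$$
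where $L$ runs over affine $n$-planes. We say that $\nu$ has *growth $n$* if $\theta_\nu$ is bounded. Its *Jones–Wolff energy* is
$$\mathcal W(\nu)=\int\!\!\int_0^\infty\beta_\nu(x,r)^2\,\theta_\nu(x,r)\,\frac{dr}r\,d\nu(x).$$
It increases with $\nu$. We use two known results.

**Theorem 2.1** ([13, Main Lemma]). *Let $\lambda$ be a compactly supported measure with bounded Lebesgue density and $\theta_\lambda\le\Lambda$. Then $\mathcal R\lambda(x)=\int\frac{y-x}{|y-x|^k}d\lambda(y)$ satisfies*
$$\int|\mathcal R\lambda|^2d\lambda\lesssim\Lambda^2\lambda(\mathbb R^d)+\mathcal W(\lambda).$$

The dependence on $\Lambda$ follows by homogeneity.

**Theorem 2.2** ([5]; see [13, Section 4]). *Let $\nu$ have compact support, growth $n$ and $\mathcal W(\nu)<\infty$. Then countably many bi-Lipschitz images of $\mathbb R^n$ cover $\nu$-almost all of $\{x:\limsup_{r\to0}\theta_\nu(x,r)>0\}$.*

This is read off from the Azzam–Tolsa corona decomposition as follows. The decomposition provides top cells $Q$, with densities $\theta_Q$, such that $\sum\theta_Q^2\nu(Q)<\infty$. Almost every point lying in only finitely many top cells belongs to the bi-Lipschitz image attached to the last one. If $x$ lies in infinitely many top cells $Q_1\supset Q_2\supset\cdots$, then $\theta_\nu(x,r)\lesssim\theta_{Q_j}$ at the scales between $Q_j$ and $Q_{j+1}$. By summability, $\theta_{Q_j}\to0$ for almost every such $x$.

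### 2.4. Doubling balls

A ball $B$ is *$a$-doubling* for $\nu$ if $0<\nu(tB)\le(at)^K\nu(B)$ for all $t\ge1$. Given a finite measure $\nu\ne0$ and any ball $B$, choose $R$ maximizing $R^{-K}\nu(RB)$. Then
$$\nu(tB)\le(2t/R)^K\nu(RB)\qquad\text{for all }t\ge1.\tag{2.2}$$
In particular $RB$ is $2$-doubling.

The next lemma is a form of the Bessel inequality for Lipschitz oscillation coefficients used in [14]. It is proved in the Appendix.

**Lemma 2.3.** *Let $\mu$ be a finite measure and $\eta\in L^2(\mu;\mathbb R^d)$. Let $a(B)$ be the supremum of $|\int\psi\eta\,d\mu|$ over the $r^{-1}$-Lipschitz functions $\psi$ that vanish outside $B$ and have $\int\psi\,d\mu=0$. Then, for some $C_0=C_0(d)\ge1$ and with $0/0=0$,*
$$\int\frac{a(B)^2}{\mu(C_0B)}\,dB\lesssim\int|\eta|^2d\mu.$$

## 3. Statement of the main results

In the first two theorems, $V$ is a $k$-varifold of locally bounded first variation in $U\subset\mathbb R^d$, and $\mu=\|\delta V\|$.

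**Theorem 3.1 (Energy of the first variation).** *Up to a $\mu$-null set, $U$ is a countable union of compact sets $G$, each of which satisfies the following for some $\Lambda,r_0>0$:*

(i) *$\|V\|(B_r(x))\le\Lambda r^k$ and $\mu(B_r(x))\le\Lambda r^{k-1}$ for $x\in G$ and $r\le r_0$;*

(ii) $\displaystyle\int_G\int_{\{0<|y-x|<r_0\}}\frac{|S^\perp(y-x)|^2}{|y-x|^{k+2}}\,dV(y,S)\,d\mu(x)<\infty$;

(iii) $\mathcal W(\mu\llcorner G)<\infty$.

**Theorem 3.2 (Boundary rectifiability).** *We have $\mu\ll\mathcal H^{k-1}$, and the set*
$$J=\Big\{x\in U:\limsup_{r\to0}r^{1-k}\mu(B_r(x))>0\Big\}$$
*is $(k-1)$-rectifiable. Moreover $\delta V\llcorner J=g\,\mathcal H^{k-1}\llcorner J$ for a vector field $g$, and $\mu\llcorner(U\setminus J)$ vanishes on sets of $\sigma$-finite $\mathcal H^{k-1}$ measure.*

*At $\mathcal H^{k-1}$-almost every $x\in J$ we have $g(x)\perp T_xJ$. At such points $V$ has tangent varifolds, and each is concentrated on the pairs $(z,S)$ with $S\supset T_xJ+\mathbb Rz$.*

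**Corollary 3.3 (Removable singularities).** *Let $\Gamma\subset U$ be relatively closed and purely $(k-1)$-unrectifiable, with locally finite $\mathcal H^{k-1}$ measure. Let $V$ be a $k$-varifold in $U$ with $\|V\|(B_r(x))\le Cr^k$ whenever $x\in\Gamma$ and $B_r(x)\subset U$. If $H\in L^1_{\rm loc}(\|V\|;\mathbb R^d)$ and $\delta V=-H\|V\|$ in $U\setminus\Gamma$, then $\delta V=-H\|V\|$ in $U$.*

Pure unrectifiability cannot be omitted, as a half-plane shows.

For a set $E$ of finite perimeter we take $\partial E$ to be the closure of the reduced boundary $\partial^*E$. We write $\nu_E$ for the outer normal and $\operatorname{div}_E$ for the tangential divergence.

**Theorem 3.4 (Contact surfaces).** *Let $d\ge3$, let $E$ be a Cheeger set of a bounded open set $\Omega\subset\mathbb R^d$, and let $\Gamma=\partial E\cap\partial\Omega$.*

(a) *Suppose that $\mathcal H^{d-2}(\Gamma)<\infty$, or that $\partial\Omega$ is Lipschitz and $\Gamma$ has $\sigma$-finite $\mathcal H^{d-2}$ measure. Then there are a $(d-2)$-rectifiable set $J\subset\Gamma$ and a field $g$ normal to $J$, with $|g|\lesssim1$, such that*
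$$\int_{\partial^*E}\big(\operatorname{div}_EX-h(\Omega)X\cdot\nu_E\big)\,d\mathcal H^{d-1}=\int_JX\cdot g\,d\mathcal H^{d-2}$$
*for all $X\in C^1(\mathbb R^d;\mathbb R^d)$. Moreover $\mathcal H^{d-2}(J)\gtrsim P(E)/\operatorname{diam}\partial E$.*

(b) *If $\partial\Omega$ is Lipschitz, then $\Gamma$ carries a nonzero measure of growth $d-2$ and finite Jones–Wolff energy.*

## 4. Approximate invariance: a bound for the Jones–Wolff energy

Let $\lambda\ne0$ be a finite measure with compact support. Let $\mathcal T$ be the class of $\phi\in C^3(\mathbb R^d)$ with $|\nabla^j\phi(z)|\le(1+|z|)^{-N}$ for $0\le j\le3$. We measure the failure of $\lambda$ to be invariant in $n$ directions by
$$\iota(B)=\inf_L\ \sup\Big\{r^{-n}\Big|\int(\partial_v\phi)_B\,d\lambda\Big|:\ \phi\in\mathcal T,\ v\in L,\ |v|=1\Big\},$$
where $L$ runs over $n$-dimensional subspaces. Let $\mathcal B$ be the family of $2$-doubling balls for $\lambda$. Since $N>K$,
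$$\iota(B)\lesssim\theta_\lambda(c,r)\qquad\text{for }B\in\mathcal B.\tag{4.1}$$

### 4.1. From invariance to flatness

**Proposition 4.1.** *If $\theta_\lambda\le\Lambda$, then*
$$\mathcal W(\lambda)\lesssim\Lambda^2\lambda(\mathbb R^d)+\int_{\mathcal B}\iota(B)^2\lambda(B)\,dB.$$

Jaye, Nazarov and Tolsa [15] bound $\mathcal W$ by a different square function, with a different method. We differentiate an $L^3$ norm along the heat flow, in the spirit of [6], and express the result through the local covariance matrices familiar from stochastic localization [11].

*Proof.* Put
$$f(c,r)=r^{-n}\int\gamma\Big(\frac{y-c}r\Big)d\lambda(y),\qquad\Phi(r)=r^{n-d}\int f(c,r)^3\,dc.$$
Since $f\lesssim\Lambda$, we have $0\le\Phi\lesssim\Lambda^2\lambda(\mathbb R^d)$. We bound $r\Phi'(r)$ from below, and by scaling we may take $r=1$.

**Step one: the derivative.** Let $z=y-c$. Let $\langle\cdot\rangle$ be the average with respect to the probability measure $f^{-1}\gamma(z)d\lambda(y)$, and let $\zeta$ and $\Sigma$ be the mean and the covariance matrix of $z$. Differentiating in $c$ and $r$ gives
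$$\nabla\log f=\zeta,\qquad\nabla^2\log f=\Sigma-I,\qquad\partial_r\log f=|\zeta|^2+\operatorname{tr}\Sigma-n.$$
As $\lambda$ has compact support, $f$ has Gaussian decay, $\zeta$ grows linearly, and $\Sigma$ is bounded with all its derivatives. This justifies the integrations by parts below.

Let $s_1\ge\dots\ge s_d\ge0$ be the eigenvalues of $\Sigma$, and let $b=\sum_{i>n}s_i$. Subtracting the integral of $\operatorname{div}(f^3\zeta)=f^3(3|\zeta|^2+\operatorname{tr}\Sigma-d)$, which is zero, we obtain
$$\tfrac12\Phi'(1)=\int f^3(\operatorname{tr}\Sigma-n)=\int f^3b+\int f^3\sum_{i\le n}(s_i-1).\tag{4.2}$$

We have $fb=\inf_L\int\operatorname{dist}(y,L)^2\gamma(z)d\lambda(y)$, the infimum being over affine $n$-planes. Hence $\beta_\lambda(x,1)^2\theta_\lambda(x,1)\lesssim(f^2b)(c)$ when $|x-c|<1$. Since $\lambda(B_1(c))\lesssim f(c)$, it follows that
$$\int\beta_\lambda(x,1)^2\theta_\lambda(x,1)\,d\lambda(x)\lesssim\int f^3b.\tag{4.3}$$

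**Step two: the last term of (4.2) is a quadratic error.** Define
$$\omega=\min_L\max_{v\in L,\,|v|=1}\big(|v\cdot\zeta|+|(\Sigma-I)v|+|\partial_v\Sigma|\big),\qquad\bar\omega=\omega\,(1+|\zeta|+|\nabla\Sigma|)^2,$$
with $L$ running over $n$-dimensional subspaces. Let $\Pi_L$ be the projection on a minimizing $L$. At every point,
$$\sum_{i\le n}(s_i-1)\ge\operatorname{tr}\big(\Pi_L(\Sigma-I)\big)\ge-n\omega.\tag{4.4}$$

Let $\Pi$ be the projection on the span of the first $n$ eigenvectors of $\Sigma$. If $s_{n+1}\le\frac14$, then $|(I-\Pi)v|\le\frac43|(\Sigma-I)v|$ for all $v$, and so $|\Pi-\Pi_L|\lesssim\omega$. If in addition $\omega$ is small, then $|s_i-1|\lesssim\omega$ for $i\le n$. Consequently
$$\sqrt b+\omega\gtrsim1\quad\text{on }Z,\tag{4.5}$$
where $Z$ is the set on which $\Sigma$ has distance at least $\frac18$ from the orthogonal projections of rank $n$.

Choose a smooth function $\chi=\chi(\Sigma)\in[0,1]$ which equals $1$ when this distance is at most $\frac18$, and vanishes when it is at least $\frac15$. Near the support of $\chi$ there is a spectral gap, so $\Pi$ is smooth and $|\partial_j\Pi|\lesssim|(\partial_j\Sigma)\Pi|$. The tensor $\nabla\Sigma=\nabla^3\log f$ is symmetric. Therefore, on this region,
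$$|\Pi\zeta|+|\nabla\Pi|\lesssim\omega\,(1+|\zeta|+|\nabla\Sigma|).$$

Let $M=I-2\Pi$ and $Y=M\operatorname{div}\Pi=-\frac12M\operatorname{div}M$. Apply $\partial_i\partial_l$ to $M_{ij}M_{jl}=\delta_{il}$, summing over repeated indices. As $M$ is symmetric, this gives $|M_{ij}\partial_i\partial_lM_{jl}|\lesssim|\nabla M|^2$. Hence $|\operatorname{div}Y|\lesssim|\nabla\Pi|^2$, a form of Walczak's divergence formula [21]. Thus
$$\begin{aligned}f^{-3}\operatorname{div}\big(f^3(\Pi\zeta-\tfrac13Y)\big)&=\operatorname{tr}\big(\Pi(\Sigma-I)\big)+3|\Pi\zeta|^2+2\,\Pi\zeta\cdot\operatorname{div}\Pi-\tfrac13\operatorname{div}Y\\&=\sum_{i\le n}(s_i-1)+O(\bar\omega^2).\end{aligned}$$

Multiply by $\chi f^3$ and integrate by parts, using $|\nabla\chi|\lesssim|\nabla\Sigma|\mathbf 1_Z$. For the part with weight $1-\chi$, use (4.4). The result is
$$\int f^3\sum_{i\le n}(s_i-1)\ge-C\int f^3\bar\omega^2-C\int_Zf^3\bar\omega.$$
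By (4.5), $\bar\omega\lesssim\sqrt b\,\bar\omega+\bar\omega^2$ on $Z$. Young's inequality and (4.2) now give
$$\Phi'(1)\ge\int f^3b-C\int f^3\bar\omega^2.\tag{4.6}$$

**Step three: the error is controlled by $\iota$.** Let
$$\omega_0=\min_L\max_{v\in L,\,|v|=1}\sum_{j=0}^2|\nabla^j\partial_vf|.$$
The three terms defining $\omega$ are the norms of the derivatives of $f^{-1}\partial_vf$ of order at most two. So $\omega\lesssim f^{-1}\omega_0\langle(1+|z|)^2\rangle$. The tensor $\nabla\Sigma$ is the third central moment of $z$, and Hölder's inequality yields
$$f^3\bar\omega^2\lesssim\omega_0^2\int(1+|z|)^{16}\gamma(z)\,d\lambda(y).$$

Choose $R$ as in (2.2) for the ball $B_1(c)$. Then $B_R(c)\in\mathcal B$, and the last integral is $\lesssim R^{-K}\lambda(B_R(c))$. If $\psi$ is a derivative of $\gamma$ of order at most two, then $\psi(R\,\cdot)\in CR^3\mathcal T$. Hence $\omega_0\lesssim R^{n+2}\iota(B_R(c))$.

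Combining this with (4.3) and (4.6), and restoring the scale, we find
$$\int\beta_\lambda(x,r)^2\theta_\lambda(x,r)\,d\lambda\le Cr\Phi'(r)+C'\sum_RR^{2n+4-K}\,r^{-d}\int_{\{c:\,RB\in\mathcal B\}}\iota(RB)^2\lambda(RB)\,dc.$$
Integrate with respect to $dr/r$. Replacing $RB$ by $B$ produces a factor $R^d$, and the sum converges because $K>2n+4+d$. ∎

### 4.2. From cones to invariance

**Lemma 4.2.** *Let $V$ be a compactly supported $k$-varifold, let $B\in\mathcal B$, and let $e\in\mathbb R^d$ with $\frac12\le|e|\le1$. Put*
$$\mathcal E_1=\sup\Big\{\Big|\delta V(X_B)-\int X_B\cdot e\,d\lambda\Big|:\ X\in C^1,\ |X|+|\nabla X|\le w\Big\},$$
$$\mathcal E_2=\frac1{r^2\lambda(B)}\iint|S^\perp(y-x)|\,w_B(x)\,w_B(y)\,dV(y,S)\,d\lambda(x).$$
*Then $r^n\iota(B)\lesssim\mathcal E_1+\mathcal E_2$.*

The constant does not depend on the mass of $V$, which may be much larger than that of $\lambda$.

*Proof.* By scaling, and by multiplying $V$, $\lambda$ and $e$ by constants, assume $B=B_1(0)$, $\lambda(B)=1$ and $|e|=1$. Fix $\varepsilon>\mathcal E_1+\mathcal E_2$. By (4.1) we may assume that $\varepsilon$ is smaller than any given dimensional constant.

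Some $x_0\in B$ satisfies $\int|S^\perp(y-x_0)|w\,dV\lesssim\varepsilon$. Move the origin to $x_0$, which changes the weights by bounded factors, and call the new variable $z$. Define two seminorms on $\mathbb R^d$:
$$p(v)=\int|S^\perp v|\,w\,dV,\qquad q(v)=p(v)+|v\cdot e|.$$
By the choice of $x_0$ and the triangle inequality,
$$\int|S^\perp z|\,w\,dV\lesssim\varepsilon,\qquad\int p(x)\,w(x)\,d\lambda(x)\lesssim\varepsilon.\tag{4.7}$$

Write $\lambda(\phi)=\int\phi\,d\lambda$ and $m(\phi)=\int\phi\,d\|V\|$. Let $|u|\le1$ and $|\phi|+|\nabla\phi|\lesssim w$. The test field $\phi u$ gives
$$(u\cdot e)\lambda(\phi)=m(\partial_u\phi)-\int S^\perp u\cdot S^\perp\nabla\phi\,dV+O(\varepsilon),\tag{4.8}$$
and in particular
$$|m(\partial_u\phi)|\lesssim\varepsilon+q(u).\tag{4.9}$$
Now let $|\nabla^j\psi|\lesssim(1+|z|)^{-N}$ for $j\le2$. We use the test field $(\partial_u\psi)z$, the first bound in (4.7), and the identity $(k+z\cdot\nabla)\partial_u=\partial_u(n+z\cdot\nabla)$. They give
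$$\lambda\big((z\cdot e)\,\partial_u\psi\big)=m\big(\partial_u(n\psi+z\cdot\nabla\psi)\big)+O(\varepsilon).\tag{4.10}$$

**Step one: the choice of $L$.** Let $\theta=\lambda(\gamma)$ and $A=\lambda(\gamma\,z\otimes z)$. Then $\theta$ is comparable to $1$, and $|A|\lesssim1$.

Apply (4.10) with $\psi=\gamma$. The function $n\gamma+z\cdot\nabla\gamma=(n-|z|^2)\gamma$ is radial, so for it the integral in (4.8) is $O(\varepsilon)$. We obtain
$$Ae=(\operatorname{tr}A-n\theta)\,e+O(\varepsilon).\tag{4.11}$$

Next let $|v|=1$ and $\phi=\partial_v((z\cdot v)\gamma)=(1-(z\cdot v)^2)\gamma$. The gradient of $\phi$ is a combination of $z$ and $v$. So (4.8) with $u=e$ gives
$$\lambda(\phi)=m\big(\partial_v\partial_e((z\cdot v)\gamma)\big)+O(\varepsilon+p(v)).$$
By (4.9),
$$|Av\cdot v-\theta|\lesssim\varepsilon+q(v)\qquad\text{for }|v|=1.\tag{4.12}$$

Let $u_1,\dots,u_{d-1}$ be an orthonormal basis of $e^\perp$ which diagonalizes the quadratic form $A$ on $e^\perp$, with eigenvalues $a_1\ge\dots\ge a_{d-1}\ge0$. By (4.11),
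$$Au_i=a_iu_i+O(\varepsilon),\qquad\sum_ia_i=n\theta+O(\varepsilon).$$
Moreover $p(Au_i)\le\int|x|\gamma(x)p(x)\,d\lambda\lesssim\varepsilon$ by (4.7), and hence $q(Au_i)\lesssim\varepsilon$.

If $a_i\ge\sqrt\varepsilon$, then (4.12) with $v=Au_i/|Au_i|$ gives $a_i=\theta+O(\sqrt\varepsilon)$. In view of the value of $\sum a_i$, this happens for exactly $n$ indices. So $L=\operatorname{span}(Au_1,\dots,Au_n)$ has dimension $n$, and
$$q(v)\lesssim\varepsilon|v|\qquad\text{for }v\in L.\tag{4.13}$$
A unit vector $v\perp L$ has $v\cdot u_i=O(\varepsilon)$ for $i\le n$, so that $Av\cdot v\lesssim\sqrt\varepsilon+|v\cdot e|$. Then (4.12) forces
$$q(v)\gtrsim|v|\qquad\text{for }v\in L^\perp.\tag{4.14}$$

**Step two: invariance along $L$.** Write $z=(z',z'')\in L\times L^\perp$, and let $z''_i$ be orthonormal coordinates on $L^\perp$. By (4.14), $|z_i''|\lesssim p(z'')+|z''\cdot e|$. The Hahn–Banach theorem provides numbers $|\alpha_i|\lesssim1$ with $|z_i''-\alpha_i\,z''\cdot e|\lesssim p(z'')$. With (4.13), this gives
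$$|z''_i-\alpha_i\,z\cdot e|\lesssim p(z)+\varepsilon|z|.\tag{4.15}$$

Let $\phi\in\mathcal T$, and let $v\in L$ be a unit vector. Decompose
$$\phi=\phi_0+\sum_iz_i''\phi_i,\qquad\phi_0(z)=\phi(z',0)\,\gamma(z''),$$
with $|\nabla^j\phi_i|\lesssim(1+|z|)^{-N}$ for $j\le2$. Explicitly, if $\psi=\phi-\phi_0$ and $\chi$ is a smooth cutoff equal to $1$ near $0$, take
$$\phi_i=\chi(z'')\int_0^1(\partial_{z_i''}\psi)(z',tz'')\,dt+(1-\chi(z''))\frac{z_i''\,\psi}{|z''|^2}.$$

The gradient of $\partial_v\phi_0$ is a combination of $z$ and of an orthonormal basis of $L$, with coefficients $O(w)$. By (4.8) with $u=e$, and then by (4.9) and (4.13),
$$\lambda(\partial_v\phi_0)=m(\partial_v\partial_e\phi_0)+O(\varepsilon)=O(\varepsilon).$$
For the other terms, (4.15) and (4.7) give
$$\lambda\big(\partial_v(z_i''\phi_i)\big)=\alpha_i\,\lambda\big((z\cdot e)\partial_v\phi_i\big)+O(\varepsilon).$$
This is $O(\varepsilon)$ by (4.10), (4.9) and (4.13). Hence $|\lambda(\partial_v\phi)|\lesssim\varepsilon$. ∎

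## 5. Proof of Theorem 3.1: the energy of the first variation

Multiplication by a smooth nonnegative cutoff preserves locally bounded first variation, and the theorem is local. We may therefore assume that $U=\mathbb R^d$, that $V$ has compact support, and that $\mu(\mathbb R^d)=1$. Fix $\varepsilon\in(0,\frac1{16})$. It suffices to find a compact set $G$ satisfying (i)–(iii) with $\mu(\mathbb R^d\setminus G)\lesssim\varepsilon$.

### 5.1. The stopping scale

Choose a Lipschitz field $\eta_0$ with $|\eta_0|\le1$ and $\|\eta-\eta_0\|_{L^2(\mu)}\le\varepsilon$. Then choose $r_0$ and $\Lambda$ with
$$r_0\operatorname{Lip}\eta_0\le\varepsilon,\qquad r_0^{-n}\le\varepsilon\Lambda,\qquad r_0^{-k}\|V\|(\mathbb R^d)\le\Lambda.\tag{5.1}$$
Fix $\varphi\in C^\infty_c(B_2(0);[0,1])$ equal to $1$ on $B_1(0)$, and put $e(B)=\int\varphi_B\eta\,d\mu\big/\int\varphi_B\,d\mu$.

A ball $B$ is *bad* if it is $24$-doubling for $\mu$, has radius $r\le r_0$, and satisfies at least one of
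$$\text{(I)}\quad|e(B)|<\tfrac12,\qquad\qquad\text{(II)}\quad\|V\|(2B)>\Lambda r^k.$$
For $\tau>0$ define
$$\ell(x)=\max\Big\{\tau,\ \sup_{B\text{ bad}}\big(4r-\tfrac12|x-c|\big)\Big\}.$$
This function is bounded and $\frac12$-Lipschitz. No ball with $r\ge\ell(c)$ is bad. Also, $\ell=\tau$ outside the open set $\mathcal O=\bigcup_{B\text{ bad}}8B$, which does not depend on $\tau$.

**Lemma 5.1.** *If $r\ge\ell(c)$, then $\mu(B)\lesssim\Lambda r^n$ and $\|V\|(B)\lesssim\Lambda r^k$.*

*Proof.* For $r>r_0$ this follows from (5.1). If $r\le r_0$ and $B$ is $2$-doubling, then (I) and (II) both fail, and
$$\tfrac12\mu(B)\le\Big|\int\varphi_B\eta\,d\mu\Big|\lesssim r^{-1}\|V\|(2B)\le\Lambda r^n.$$
In general, choose $R$ as in (2.2) for $\mu$, so that the lemma holds for $RB$. Then $\theta_\mu(c,t)\lesssim\Lambda(t/Rr)^{K-n}$ for $r\le t\le Rr$. This gives the first bound, and (2.1) with $s=Rr$ gives the second. ∎

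### 5.2. The smoothed measure

Let $\lambda$ be the law of $\tilde x=x+\ell(x)\xi$, where $x$ has law $\mu$ and $\xi$ is independent of $x$ and uniform in $B_1(0)$. Since $\frac12\ell(x)\le\ell(\tilde x)\le\frac32\ell(x)$,
$$\lambda(B)\le\mu(4B)\quad\text{and}\quad\mu(B)\le\lambda(3B)\qquad\text{if }r\ge\ell(c).\tag{5.2}$$
The Lebesgue density of $\lambda$ at $x$ is $\lesssim\ell(x)^{-d}\mu(B_{2\ell(x)}(x))\lesssim\Lambda\ell(x)^{n-d}$. Hence, for every ball,
$$\theta_\lambda(c,r)\lesssim\Lambda\min\{1,r/\ell(c)\}.\tag{5.3}$$
Define
$$\mathcal D=\iint\frac{|S^\perp(y-x)|^2}{(\ell(x)+|y-x|)^{k+2}}\,dV(y,S)\,d\mu(x),\qquad\mathcal M=\int\frac{\|V\|(B_{\ell(x)}(x))}{\ell(x)^k}\,d\mu(x).$$
Both are finite, because $\ell\ge\tau$.

**Proposition 5.2.** $\mathcal W(\lambda)\lesssim\Lambda^2+\Lambda\mathcal D$.

*Proof.* By Proposition 4.1 it suffices to bound $\int_{\mathcal B}\iota(B)^2\lambda(B)\,dB$. By (4.1) and (5.3), the balls with $r<\ell(c)$ contribute at most a constant times
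$$\Lambda^2\int\!\!\int_0^{2\ell(x)}\frac{r^2}{\ell(x)^2}\,\frac{dr}r\,d\lambda(x)\lesssim\Lambda^2.$$
Those with $r>r_0/4$ contribute $\lesssim r_0^{-2n}\le\Lambda^2$.

Now let $B\in\mathcal B$ with $\ell(c)\le r\le r_0/4$. By (5.2), $\mu(tB)\le(6t)^K\lambda(B)$ for $t\ge1$, and $\lambda(B)\le\mu(4B)$. So $4B$ is $24$-doubling for $\mu$. It is not bad, and Lemma 4.2 therefore applies with $e=e(4B)$.

Since $\ell(x)\le r+\frac12|x-c|$, we have $w_B\lesssim w_B(x)$ on $B_{\ell(x)}(x)$. Thus a function $\phi$ with $|\phi|+|\nabla\phi|\le w$ satisfies
$$\Big|\int\phi_B\,d(\mu-\lambda)\Big|\lesssim\int\frac\ell r\,w_B\,d\mu.$$
Split $\phi=\sum_{R\ge8}\phi^R$, with $\phi^R$ supported in $B_R(0)$ and $\|\phi^R\|_{C^1}\lesssim R^{1-N}$. Subtract from $\phi^R_B$ the multiple of $\varphi_{4B}$ that makes its $\mu$-integral zero. The coefficient is $O(R^{K+1-N})$, and the integral against $(\eta-e)\mu$ does not change. Therefore, with $a$ as in Lemma 2.3,
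$$\mathcal E_1\lesssim\sum_RR^{K+2-N}a(RB)+\int\frac\ell r\,w_B\,d\mu.\tag{5.4}$$

Lemma 5.1 gives $\int w_B\,d\|V\|\lesssim\Lambda r^k$. As $|S^\perp(y-\tilde x)|\le|S^\perp(y-x)|+\ell(x)$, the Cauchy–Schwarz inequality yields
$$r^{-n}\mathcal E_2\lesssim\frac1{\lambda(B)}\int\Big[\frac{\Lambda^2\ell(x)^2}{r^2}+\frac\Lambda{r^{k+2}}\int|S^\perp(y-x)|^2w_B(y)\,dV\Big]^{1/2}w_B(x)\,d\mu(x).\tag{5.5}$$
We have $r+\ell(x)+|y-x|\lesssim r(1+|x-c|/r)(1+|y-c|/r)$. So the expression in square brackets is $\lesssim(1+|x-c|/r)^{k+3}F(x,r)$, where
$$F(x,r)=\frac{\Lambda^2\,r\,\ell(x)^2}{(r+\ell(x))^3}+\Lambda\int\frac{r\,|S^\perp(y-x)|^2}{(r+\ell(x)+|y-x|)^{k+3}}\,dV(y,S).$$

Insert (5.4) and (5.5) in Lemma 4.2. Use $r^{-n}\lesssim\Lambda/\lambda(B)$ for the terms coming from (5.4). Then apply Cauchy–Schwarz, together with $\int w_B\,d\mu\lesssim\lambda(B)$ and $\mu(C_0RB)\lesssim R^K\lambda(B)$. This gives
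$$\iota(B)^2\lambda(B)\lesssim\Lambda^2\sum_RR^{2K+2-N}\frac{a(RB)^2}{\mu(C_0RB)}+\int\frac{F(x,r)}{(1+|x-c|/r)^{d+1}}\,d\mu(x).$$
Integrate with respect to $dB$. The first term contributes $\lesssim\Lambda^2$ by Lemma 2.3, since $N>2K+2+d$. The second contributes
$$\lesssim\int\!\!\int_0^\infty F(x,r)\,\frac{dr}r\,d\mu(x)\lesssim\Lambda^2+\Lambda\mathcal D.\qquad∎$$

### 5.3. The averaged monotonicity formula

**Proposition 5.3.** $\mathcal M+\mathcal D\lesssim\varepsilon\big(\Lambda+\mathcal W(\lambda)^{1/2}\big)$.

*Proof.* We use the antisymmetric kernel
$$\kappa(x,y)=\frac{y-x}{\max\{|y-x|,\ell(x),\ell(y)\}^k}.$$
It is a variant of the suppressed kernels of Nazarov, Treil and Volberg [19], chosen so that its tangential divergence is nonnegative.

**Step one: positivity.** Fix $x$, and put $z=y-x$, $\rho(y)=\max\{\ell(x),\ell(y)\}$ and $X=\kappa(x,\cdot)$. Where $|z|>\rho$ we have $\operatorname{div}_SX=k|S^\perp z|^2|z|^{-k-2}$. Where $|z|<\rho$ we have $\rho\le2\ell(x)$ and, almost everywhere,
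$$\operatorname{div}_SX\ge k\rho^{-k}\big(1-|z||\nabla\rho|/\rho\big)\ge\tfrac k2\rho^{-k}.$$
The set $\{|z|=\rho\}$ meets each ray from $x$ once, so it is Lebesgue null. Hence, for almost every $y$ and every $S$,
$$\operatorname{div}_SX\gtrsim\ell(x)^{-k}\mathbf 1_{\{|z|<\ell(x)\}}+\frac{|S^\perp z|^2}{(\ell(x)+|z|)^{k+2}}.$$
The field $X$ is Lipschitz, and the right side is lower semicontinuous in $y$. Test $\delta V$ with mollifications of $X$, apply Fatou's lemma, and integrate in $x$. We obtain
$$\mathcal M+\mathcal D\lesssim\iint\kappa(x,y)\cdot\eta(y)\,d\mu(y)\,d\mu(x).$$

**Step two: cancellation.** Let $T(x)=\int\kappa(x,y)\,d\mu(y)$. By antisymmetry, the last integral equals
$$-\int(\eta-\eta_0)\cdot T\,d\mu+\frac12\iint\kappa(x,y)\cdot\big(\eta_0(y)-\eta_0(x)\big)\,d\mu\,d\mu.$$
In the double integral, the pairs with $|y-x|\le r_0$ contribute $\lesssim\Lambda r_0\operatorname{Lip}\eta_0$ by Lemma 5.1. The other pairs contribute $\lesssim r_0^{-n}$. By (5.1),
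$$\mathcal M+\mathcal D\lesssim\varepsilon\|T\|_{L^2(\mu)}+\varepsilon\Lambda.\tag{5.6}$$

**Step three: comparison of $T$ with $\mathcal R\lambda$.** Fix $x$ and $\tilde x\in B_s(x)$, where $s=\ell(x)$, and let $\kappa_s(z)=z/\max\{|z|,s\}^k$.

The kernels $\kappa(x,y)$ and $\kappa_s(y-x)$ are bounded by $s^{-n}$ and agree for $|y-x|\ge2s$. So Lemma 5.1 gives the first formula below, and (5.3) gives the second:
$$T(x)=\int\kappa_s(y-x)\,d\mu(y)+O(\Lambda),\qquad\mathcal R\lambda(\tilde x)=\int\kappa_s(y-\tilde x)\,d\lambda(y)+O(\Lambda).$$
We have $|\nabla\kappa_s(z)|\lesssim(s+|z|)^{-k}$ and $s+\ell(y)\le2s+\frac12|y-x|$. Hence, for $\tilde y\in B_{\ell(y)}(y)$,
$$|\kappa_s(\tilde y-\tilde x)-\kappa_s(y-x)|\lesssim\frac{s+\ell(y)}{(s+|y-x|)^k}.$$
It follows that
$$|T(x)-\mathcal R\lambda(\tilde x)|\lesssim\Lambda+\Psi(x),\qquad\Psi(x)=\int\frac{\ell(y)\,d\mu(y)}{(\ell(y)+|y-x|)^k}.$$

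Let $0\le u\in L^2(\mu)$, and let $u^*$ be its centred maximal function with respect to $\mu$. Fubini's theorem and Lemma 5.1, applied to balls centred at $y$, give
$$\int u\Psi\,d\mu\lesssim\Lambda\int u^*d\mu\lesssim\Lambda\|u\|_{L^2(\mu)}.$$
So $\|\Psi\|_{L^2(\mu)}\lesssim\Lambda$. Averaging over $\tilde x$ and using Theorem 2.1, we get $\|T\|_{L^2(\mu)}\lesssim\Lambda+\mathcal W(\lambda)^{1/2}$. Insert this in (5.6). ∎

### 5.4. Conclusion of the proof

Propositions 5.2 and 5.3 give $\mathcal M+\mathcal D\lesssim\varepsilon\Lambda+\varepsilon\sqrt{\Lambda\mathcal D}$. Since $\mathcal D$ is finite, we have, uniformly in $\tau$,
$$\mathcal M+\mathcal D\lesssim\varepsilon\Lambda,\qquad\mathcal W(\lambda)\lesssim\Lambda^2.\tag{5.7}$$

We claim that $\mu(\mathcal O)\lesssim\varepsilon$. Call a bad ball $B$ *maximal* if $4r'-\frac12|c-c'|\le8r$ for every bad ball $B'=B_{r'}(c')$. If this fails for some $B'$, then $r'>2r$ and $8B\subset8B'$. Bad radii are bounded, so $\mathcal O$ is the union of the balls $8B$ with $B$ maximal. By Vitali's lemma there are maximal balls $B_i$ such that the $8B_i$ are disjoint and the $40B_i$ cover $\mathcal O$. By doubling, $\mu(\mathcal O)\lesssim\sum\mu(B_i)$.

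Suppose that $B=B_i$ satisfies (I). Since $|\eta|=1$,
$$\frac12\int\varphi_B\,d\mu\le\int\varphi_B|\eta-e(B)|\,d\mu\le2\int\varphi_B|\eta-\eta_0(c)|\,d\mu.$$
On $2B$ we have $|\eta_0-\eta_0(c)|\le\frac18$, so $\mu(B)\le8\int_{2B}|\eta-\eta_0|\,d\mu$. These balls have total measure at most $8\varepsilon$.

Suppose that $B=B_i$ satisfies (II) and $r\ge\tau$. By maximality, $3r\le\ell\le9r$ on $B$. The integrand of $\mathcal M$ is therefore at least $9^{-k}\Lambda$ on $B$. By (5.7) these balls have total measure $\lesssim\varepsilon$. The family $\{B_i\}$ does not depend on $\tau$, so letting $\tau\to0$ proves the claim.

Let $G=\operatorname{spt}\mu\setminus\mathcal O$. On $G$ we have $\ell=\tau$. As $\tau\to0$, Lemma 5.1 gives (i) with the constant $C\Lambda$, and the bound on $\mathcal D$ gives (ii) by monotone convergence.

Finally, let $\nu=\mu\llcorner G$, and let $\nu_\tau$ be its convolution with the uniform probability measure on $B_\tau(0)$. Then $\nu_\tau\le\lambda$, so $\mathcal W(\nu_\tau)\lesssim\Lambda^2$. Because balls are open, for all $x,\xi,r$ we have
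$$(\beta_\nu^2\theta_\nu)(x,r)\le\liminf_{\tau\to0}\,(\beta_{\nu_\tau}^2\theta_{\nu_\tau})(x+\tau\xi,r).$$
Fatou's lemma gives $\mathcal W(\nu)\lesssim\Lambda^2$, which is (iii). ∎

## 6. Proof of Theorems 3.2 and 3.4: rectifiability and contact surfaces

### 6.1. Proof of Theorem 3.2

Theorem 3.1(i) implies $\mu\ll\mathcal H^n$. By the density theorems [3, Theorem 2.56], the measure $\mathcal H^n\llcorner J$ is $\sigma$-finite and absolutely continuous with respect to $\mu$, and $\mu\llcorner(U\setminus J)$ vanishes on sets of $\sigma$-finite $\mathcal H^n$ measure. The Radon–Nikodym theorem provides $g$.

Let $G$ be one of the sets in Theorem 3.1. The measure $\mu\llcorner G$ has growth $n$ and finite energy. By Besicovitch's differentiation theorem, it has positive upper $n$-density at $\mu$-almost every point of $G\cap J$. Theorem 2.2 and the relation $\mathcal H^n\llcorner J\ll\mu$ then show that $J$ is rectifiable.

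At almost every $x\in J$, the rescalings of $\delta V$ therefore converge to $g(x)\mathcal H^n\llcorner T_xJ$. By Theorem 3.1(i), tangent varifolds $W$ exist at $x$. They satisfy $\sup_tt^{-k}\|W\|(B_t(0))<\infty$ and $\delta W=g(x)\mathcal H^n\llcorner T_xJ$.

By Theorem 3.1(ii) and Egorov's theorem, we may assume that $x$ is a $\mu$-density point of a set $G'$ such that
$$r^{-k-2}\int_{\{|y-x'|<r\}}|S^\perp(y-x')|^2\,dV\to0\qquad\text{as }r\to0,\text{ uniformly for }x'\in G'.$$
Each $z_0\in T_xJ$ is a limit of points $(x_r-x)/r$ with $x_r\in G'$. Hence $z-z_0\in S$ for $W$-almost every $(z,S)$. Taking for $z_0$ the origin and a basis of $T_xJ$, we get $S\supset T_xJ+\mathbb Rz$.

For $v\in T_xJ$, the field $X=(\partial_v\gamma)z-(n-|z|^2)\gamma\,v$ satisfies $\operatorname{div}_SX=0$ whenever $z\in S$. Its Gaussian decay makes it admissible for $W$. Thus
$$0=\int_{T_xJ}X\cdot g(x)\,d\mathcal H^n=-(2\pi)^{n/2}\,v\cdot g(x).\qquad∎$$

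### 6.2. Proof of Corollary 3.3

The distribution $\sigma=\delta V+H\|V\|$ is supported in $\Gamma$. We first show that it is a measure, without using unrectifiability.

Let $X$ be supported in a fixed compact set $Q\subset U$. Cover $\Gamma\cap Q$ by finitely many balls centred on it, with arbitrarily small radii $r_i$ and $\sum r_i^n\lesssim\mathcal H^n(\Gamma\cap Q)+1$. Let $\chi_i$ be cutoffs equal to $1$ on these balls and supported in their doubles, with $|\nabla\chi_i|\lesssim1/r_i$. Put $\chi=1-\prod(1-\chi_i)$. Then
$$|\sigma(X)|=|\sigma(\chi X)|\lesssim\|X\|_\infty\Big(C\sum r_i^n+\int_Q|H|\,d\|V\|\Big)+C\|\nabla X\|_\infty\sum r_i^k.$$
The last term tends to zero with the radii. So $\sigma$ is a measure, and $V$ has locally bounded first variation.

The same covers show that $\|V\|(\Gamma)=0$. Hence $\sigma=\delta V\llcorner\Gamma$, which equals $g\,\mathcal H^n\llcorner(J\cap\Gamma)$ by Theorem 3.2. This vanishes because $\Gamma$ is purely unrectifiable. ∎

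### 6.3. Proof of Theorem 3.4

Let $V$ be the varifold of $\partial^*E$, so that $k=d-1$. Write $h=h(\Omega)$ and
$$\sigma=\delta V-h\,\nu_E\|V\|.$$
The set $E$ minimizes $P-h\mathcal L^d$ among the subsets of $\Omega$. Variations inside $\Omega$ show that $\sigma$ is supported in $\Gamma$. Comparison with $E\setminus B_r(x)$ gives
$$\|V\|(B_r(x))\lesssim r^{d-1}\qquad\text{for all }x\text{ and all }r\le1/h.\tag{6.1}$$
Since $P(E)=h\mathcal L^d(E)$, the field $X(x)=x-x_0$ gives, for any $x_0$,
$$\sigma(X)=(d-1)P(E)-dh\,\mathcal L^d(E)=-P(E).\tag{6.2}$$

In every case of the theorem, $\sigma$ is a measure. If $\mathcal H^{d-2}(\Gamma)<\infty$, this follows from (6.1) and the covering argument of Section 6.2. If $\partial\Omega$ is Lipschitz, then near each boundary point there is a basis $v_1,\dots,v_d$ of directions pointing into $\Omega$. For a smooth $\phi\ge0$ supported there, the flow of $\phi v_j$ maps $\Omega$ into itself for positive times. Minimality gives $\sigma(\phi v_j)\ge0$, so each component $\sigma\cdot v_j$ is locally a nonnegative measure. Thus Theorems 3.1 and 3.2 apply to $V$.

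(a) Here $\|V\|(\Gamma)=0$, so $\sigma=\delta V\llcorner\Gamma$. By (6.1), the set $J$ of Theorem 3.2 lies in $\Gamma$. Hence $\sigma=g\,\mathcal H^{d-2}\llcorner J$, with $g$ normal to $J$. Tangent varifolds have mass $\lesssim1$ in the unit ball, again by (6.1), and testing their first variation gives $|g|\lesssim1$. With $x_0\in\partial E$, formula (6.2) yields
$$P(E)\lesssim\mathcal H^{d-2}(J)\operatorname{diam}\partial E.$$

(b) Suppose first that $\|V\|(\Gamma)>0$, and take $\nu=\|V\|\llcorner\Gamma$. By (6.1), $\beta_\nu^2\le\theta_\nu\le C_E\min\{r,r^{2-d}\}$. So $\nu$ has growth $d-2$ and finite energy.

Otherwise $\sigma=\delta V\llcorner\Gamma$, and (6.2) shows that $\mu(\Gamma)>0$. Some set $G$ from Theorem 3.1 then has $\mu(G\cap\Gamma)>0$, and we take $\nu=\mu\llcorner(G\cap\Gamma)$. ∎

## 7. Appendix

**Proof of Lemma 2.3.** There are finitely many dyadic grids such that each ball $B$ lies in a cube $Q$ of one of them, with side $l(Q)$ comparable to $r$. Then $Q\subset C_0B$, and the balls assigned to a given cube have $dB$-measure $\lesssim1$.

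Let $\Delta_{Q'}\eta$ be the martingale differences of $\eta$ with respect to $\mu$ in the grid of $Q$. Let $\psi$ be as in the definition of $a(B)$. Both $\psi$ and $\Delta_{Q'}\eta$ have $\mu$-integral zero, so
$$\Big|\int\psi\eta\,d\mu\Big|\le\sum_{Q'\subset Q}\Big|\int\psi\,\Delta_{Q'}\eta\,d\mu\Big|\lesssim\sum_{Q'\subset Q}\frac{l(Q')}{l(Q)}\,\mu(Q')^{1/2}\,\|\Delta_{Q'}\eta\|_{L^2(\mu)}.$$
By Cauchy–Schwarz,
$$a(B)^2\lesssim\mu(Q)\sum_{Q'\subset Q}\frac{l(Q')}{l(Q)}\|\Delta_{Q'}\eta\|_{L^2(\mu)}^2.$$
Divide by $\mu(C_0B)$, integrate over the balls assigned to $Q$, and sum over $Q$. The lemma follows from $\sum_{Q\supset Q'}l(Q')/l(Q)\le2$ and the orthogonality of martingale differences. ∎

## References

[1] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[2] W. K. Allard, *On the first variation of a varifold: boundary behavior*, Ann. of Math. 101 (1975).

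[3] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[4] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, *Dimensional estimates and rectifiability for measures satisfying linear PDE constraints*, Geom. Funct. Anal. 29 (2019).

[5] J. Azzam, X. Tolsa, *Characterization of $n$-rectifiability in terms of Jones' square function: Part II*, Geom. Funct. Anal. 25 (2015).

[6] J. Bennett, A. Carbery, T. Tao, *On the multilinear restriction and Kakeya conjectures*, Acta Math. 196 (2006).

[7] M. Caroccia, S. Ciani, *Dimensional lower bounds for contact surfaces of Cheeger sets*, J. Math. Pures Appl. 157 (2022); arXiv:2005.06439.

[8] D. Dąbrowski, X. Tolsa, *The measures with $L^2$-bounded Riesz transform and the Painlevé problem*, arXiv preprint, 2024.

[9] G. David, P. Mattila, *Removable sets for Lipschitz harmonic functions in the plane*, Rev. Mat. Iberoam. 16 (2000).

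[10] L. De Masi, *Rectifiability of the free boundary for varifolds*, Indiana Univ. Math. J. 70 (2021), 2603–2651.

[11] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[12] H. Federer, W. H. Fleming, *Normal and integral currents*, Ann. of Math. 72 (1960).

[13] D. Girela-Sarrión, *Geometric conditions for the $L^2$-boundedness of singular integral operators with odd kernels with respect to measures with polynomial growth in $\mathbb R^d$*, J. Anal. Math. 137 (2019); arXiv:1505.07264.

[14] B. Jaye, F. Nazarov, M. C. Reguera, X. Tolsa, *The Riesz transform of codimension smaller than one and the Wolff energy*, Mem. Amer. Math. Soc. 266 (2020).

[15] B. Jaye, F. Nazarov, X. Tolsa, *The measures with an associated square function operator bounded in $L^2$*, Adv. Math. 339 (2018); arXiv:1612.04754.

[16] C. Mantegazza, *Curvature varifolds with boundary*, J. Differential Geom. 43 (1996).

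[17] A. Naber, D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020).

[18] F. Nazarov, X. Tolsa, A. Volberg, *The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions*, Publ. Mat. 58 (2014).

[19] F. Nazarov, S. Treil, A. Volberg, *The $Tb$-theorem on non-homogeneous spaces that proves a conjecture of Vitushkin*, arXiv:1401.2479.

[20] OpenAI, *Riesz transforms and uniform rectifiability in higher codimension*, preprint, 2026, github.com/openai/math.

[21] P. Walczak, *An integral formula for a Riemannian manifold with two orthogonal complementary distributions*, Colloq. Math. 58 (1990).
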